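\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newenvironment{poliabstract}[1]{\renewcommand{\abstractname}{#1}\begin{abstract}}{\end{abstract}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\ve}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Long-time tails in the Lorentz gas]{From free flights to long-time tails in the multidimensional Lorentz gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{poliabstract}{Abstract}
A point particle moves among hard spheres of radius $\rho$ centred on a lattice in $\R^d$, $d\ge3$. Dettmann conjectured that the time correlations of this flow are carried, to leading order, by the trajectories that do not collide. We prove this for every lattice, every sufficiently small fixed $\rho$ and all H\"older observables, with an error $O(t^{-1-1/(20d)})$. It follows that the velocity autocorrelation function is asymptotic to $A/t$ and the mean square displacement to $2At\ln t$, with an explicit constant $A$.
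\end{poliabstract}

\begin{poliabstract}{R\'esum\'e}
Nous d\'emontrons la conjecture de Dettmann sur les corr\'elations du gaz de Lorentz p\'eriodique en dimension $d\ge3$, pour des sph\`eres de rayon fix\'e assez petit. L'autocorr\'elation de la vitesse est \'equivalente \`a $A/t$ et le d\'eplacement quadratique moyen \`a $2At\ln t$, o\`u $A$ est explicite.
\end{poliabstract}

\section{Introduction}

Anomalous transport originates in slowly decaying time correlations. One of the simplest mechanical systems where it is expected is the periodic Lorentz gas with infinite horizon. With probability of order $1/t$, the particle travels up to time $t$ inside an empty slab between the scatterers. Friedman and Martin \cite{FM} accordingly predicted a $1/t$ tail for the velocity autocorrelation function (see \cite{BLD} for higher dimensions).

Dettmann \cite{De} turned this picture into three conjectures. The first two concern the geometry of free flights, and were proved by N\'andori, Sz\'asz and Varj\'u \cite{NSV}. The third is dynamical and was left open. Let $\Phi_t$ be the flow, $\nu$ the Liouville measure and $\tau$ the time of the first collision. The conjecture states that, for H\"older functions $f,g$ of mean zero,
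\begin{equation}\label{conj}
\int_{\{\tau<t\}}f\cdot g\circ\Phi_t\,d\nu=o\big(\nu(\tau>t)\big),\qquad t\to\infty
\end{equation}
(\cite[Conjecture 3]{NSV}).

In the plane, the superdiffusive central limit theorem is proved in \cite{SV}, \cite{CD}, and the upper bound $O(1/t)$ on correlations in \cite{BBM}, for observables that are smooth along the flow. Much less is available for $d\ge3$. Marklof and T\'oth \cite{MT} prove superdiffusion when the radius is sent to zero before time is sent to infinity. For fixed scatterers, B\'alint and T\'oth \cite{BT} obtain exponential mixing of the collision map, assuming finite horizon and a bound on the complexity of the singularities. According to \cite{Ex}, no table is known to satisfy that bound. We know of no published rate of mixing for the flow when $d\ge3$.

Here we prove \eqref{conj}, with a power saving, in every dimension $d\ge3$, for spheres of any sufficiently small fixed radius on an arbitrary lattice. This gives the exact asymptotics of all H\"older correlations. No complexity assumption is made. The conjecture is stated for general periodic scatterers, and we do not settle it for large spheres or other shapes.

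The scheme of the proof comes from Basile's study of the two-dimensional phonon Boltzmann equation \cite{Ba}. There the motion is described by a Markov chain and a clock whose increments have tail $x^{-2}$. The flights are cut at a high level. The central part is controlled by the mixing of the chain and the extremal part by a first moment bound, while a gap estimate for the chain gives a rate of convergence in continuous time. The flights of the Lorentz gas have the same tail. We cut them slightly below $t$. The central part then relaxes well before time $t$, and only a single long flight can still correlate $f$ with $g$. For flows, truncation of the roof function goes back to Melbourne \cite{Me}.

Our dynamics is deterministic, so the chain and its gap have to be constructed. Markov approximations of flows and growth lemmas are due to Chernov \cite{Ch1}, \cite{Ch2}. What replaces the complexity bound is a count of itineraries by geometry of numbers (Lemma \ref{count}). It shows that grazing collisions cost a bounded factor per collision, uniformly in the radius $\rho$, whereas the expansion is at least of order $1/\rho$. We also use the description of orbits as shortest paths (compare \cite{BFK}), a finite difference version of the monotone form of \cite{LW}, and Hill's formula \cite{BoT}. High frequencies are treated by comparing the lengths of two nearby orbits, an idea of Dolgopyat \cite{Do} (see also \cite{Li}).

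\section{The model}

Let $d\ge3$ and let $\cL\subset\R^d$ be a lattice whose shortest nonzero vector has length one. An open ball of radius $\rho<1/4$ is centred at each lattice point. The particle has unit speed and is reflected specularly. This defines a flow $\Phi_t$ on
\[
\mathcal M=\big((\R^d/\cL)\setminus B_\rho\big)\times S^{d-1},
\]
which preserves the normalized Lebesgue measure $\nu$. We write $F(t)=\nu(\tau>t)$. H\"older continuity on $\mathcal M$ refers to the Euclidean distance, with no matching condition at collisions. In particular the velocity is an admissible observable.

Each pair $\pm\zeta$ of primitive vectors of the dual lattice $\cL^*$ with $2\rho|\zeta|<1$ defines a \emph{corridor}
\[
H=\{q:\operatorname{dist}(\langle\zeta,q\rangle,\mathbb Z)>\rho|\zeta|\}
\]
of width $w_H=|\zeta|^{-1}-2\rho$. We set
\[
A_H=\frac{|S^{d-2}|}{|S^{d-1}|}\,w_H\,\nu(H\times S^{d-1}),\qquad A=\sum_HA_H .
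\]
Let $F_H(t)$ be the probability of staying in $H$ during $[0,t]$. If there is at least one corridor, as is the case for small $\rho$, then \cite[Theorem 1]{NSV} gives
\begin{equation}\label{nsv}
F(t)\sim\sum_HF_H(t),\qquad t\to\infty .
\end{equation}

The $j$-th collision takes place at $z_j+\rho n_j$, with $z_j\in\cL$ and $|n_j|=1$. It is followed by flight $j$, which has velocity $v_j$, length $L_j\ge1/2$ and \emph{symbol} $\kappa_j=z_{j+1}-z_j$. With $\theta_j=\langle n_j,v_j\rangle>0$ we have
\begin{equation}\label{law}
L_jv_j=\kappa_j+\rho(n_{j+1}-n_j),\qquad v_j-v_{j-1}=2\theta_jn_j .
\end{equation}
A \emph{word} is a finite sequence of symbols. The probability measure $\mu$ proportional to $\theta_0\,dn_0\,dv_0$ is invariant under the collision map and under time reversal.

\section{Main results}

Throughout, $\beta=1/(20d)$.

\begin{theorem}\label{th1}
There is $\rho_0=\rho_0(\cL)>0$ with the following property. For every $\rho\le\rho_0$ and $\alpha\in(0,1]$ there is a constant $C$ such that, for all $\alpha$-H\"older functions $f,g$ of mean zero and all $t\ge1$,
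\[
\Big|\int_{\{\tau<t\}}f\cdot g\circ\Phi_t\,d\nu\Big|\le C\,\|f\|_{C^\alpha}\|g\|_{C^\alpha}\,t^{-1-\beta}.
\]
\end{theorem}

The trajectories without collisions can be integrated explicitly. Let $f_H(v)$ be the mean of $f(\cdot,v)$ over $H$, and let $\langle\cdot\rangle_H$ denote the mean over the unit vectors $v$ parallel to $H$.

\begin{theorem}\label{th2}
For $\rho\le\rho_0$ and H\"older functions $f,g$ of mean zero,
\[
\lim_{t\to\infty}t\int f\cdot g\circ\Phi_t\,d\nu=\sum_HA_H\,\langle f_H\,g_H\rangle_H .
\]
\end{theorem}

Finally we consider the position $q(t)\in\R^d$ and the velocity $v(t)$.

\begin{theorem}\label{th3}
For $\rho\le\rho_0$, as $t\to\infty$,
\[
\int\langle v(0),v(t)\rangle\,d\nu=F(t)+O(t^{-1-\beta})\sim\frac At,
\qquad
\int|q(t)-q(0)|^2d\nu\sim2A\,t\ln t .
\]
\end{theorem}

\section{Sketch of the proof}

In this section we derive the theorems in full from three propositions, whose proofs are postponed to Section \ref{det}. We assume $\rho\le\rho_0$. The constants in $\lesssim$ and $\asymp$ may depend on $\cL$, $\rho$ and $\alpha$.

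\subsection{The chain and its clock}

The first proposition says that long flights are isolated.

\begin{proposition}\label{tails}
For $x\ge2$ and $N\ge1$,
\[
\mu(L_0>x)\lesssim x^{-2},\qquad \sum_{j=1}^N\mu(L_0>x,\,L_j>x)\lesssim(x+N)\,x^{-3-8\beta}.
\]
\end{proposition}

Let $m$ be even and put $U_j=(\kappa_{j-m},\dots,\kappa_{j+m-1})$. For each value of $(U_0,U_1)$ of positive probability we fix one orbit realizing it, and call its flight $0$ the \emph{model flight}. Let $T_j$ be the length of the model flight of $(U_j,U_{j+1})$. Then $T_j\ge1/2$ and $|T_j-L_j|\le1$.

Let $\Pro$ be the law of the stationary Markov chain $(U_j)$ for which $(U_0,U_1)$ has the same distribution as under $\mu$. Given a level $\ell$, we define
\[
T_j^<=\min(T_j,\ell),\qquad \cE_\omega(\phi)=\E\big|\phi(U_0)-e^{i\omega T_0^<}\phi(U_1)\big|^2,\quad\omega\in\R .
\]
There are constants $c_*,C_*>0$, depending on $\cL$ and $\rho$, such that the next two statements hold for all large $m$ with
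\[
\ve=e^{-c_*m},\qquad K=e^{C_*\sqrt m}.
\]

\begin{proposition}\label{markov}
The laws of $(U_0,\dots,U_N)$ under $\mu$ and $\Pro$ differ by at most $N^2\ve$ in total variation. Outside a set of $\mu$-measure $\ve$, flight $0$ and its model have starting points, velocities and lengths within $\ve$ of each other.
\end{proposition}

\begin{proposition}\label{gap}
Let $\ell\ge m^2$ and $|\omega|\le1/\ve$. Every bounded complex function $\phi$ of $U_0$ satisfies
\begin{align}
\Var\phi&\le K\cE_0(\phi)+\ve\|\phi\|_\infty^2,\label{gap0}\\
\min(1,\omega^2)\,\E|\phi|^2&\le K\cE_\omega(\phi)+\ve\|\phi\|_\infty^2.\label{gap1}
\end{align}
\end{proposition}

\subsection{Proof of Theorem \ref{th1}}

Let $f,g$ be real with norm at most one, and let $t$ be large. We set
\[
\ell=t^{1-2\beta},\qquad s_0=t^{1-\beta},\qquad N=\lceil2t\rceil+2,
\]
and take the least even $m$ with $\ve\le t^{-100/\alpha}$. Then $m\asymp\ln t$, $K=t^{o(1)}$ and $K/\ln t\to\infty$.

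Running the model flights one after another gives a piecewise continuous path $X_s$ in $\mathcal M$. Sample the chain from $\Pro$ and place the time origin in flight $0$ according to Lebesgue measure. This defines a finite measure $\mathbf P$ on paths, invariant under time shifts. With $\mu$ and the true flights, the same construction gives the billiard flow under $\E_\mu[L_0]\,\nu$.

Let $\mathcal C$ be the event that flight $0$ ends before time $t$. On $\mathcal C$ the origin is within $t$ of the end of flight $0$, and at most $N$ flights meet $[0,t]$. Replace the true flights by their models. Outside an event of probability $N\ve$ this moves the collision times by $O(N\ve)$. It therefore changes $Z=f(X_0)g(X_t)$ by $O((N\ve)^\alpha)$, except for a set of origins of length $O(N^2\ve)$. Replacing next $\mu$ by $\Pro$, we get
\begin{equation}\label{model}
\E_\mu[L_0]\int_{\{\tau<t\}}f\cdot g\circ\Phi_t\,d\nu=\mathbf E[Z;\mathcal C]+O(t^3\ve^\alpha).
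\end{equation}

Call a flight \emph{long} if $T_j>\ell$. Let $\mathbf P^<$ be defined like $\mathbf P$, with each flight stopped at time $T_j^<$. Let $\bar f,\bar g$ be the normalized means of $f,g$ under $\mathbf P^<$. By Propositions \ref{tails} and \ref{markov}, $|\bar f|+|\bar g|\lesssim1/\ell$. Let $h(u,s)$ be the expectation of $g(X_s)$ for the truncated process, given that $U_0=u$ and that flight $0$ starts at time $0$.

\begin{lemma}\label{central}
We have $\E\int_{s_0}^t|h(U_0,s)-\bar g|\,ds\lesssim t^{-4}$. The same holds for $f$ and the process run backwards.
\end{lemma}

We postpone the proof to Section \ref{rate}. Let $\mathcal B$ be the event that a long flight meets $[0,t]$. Outside $\mathcal B$, the measures $\mathbf P$ and $\mathbf P^<$ agree on $[0,t]$ and $\mathcal C$ holds. Hence
\begin{equation}\label{split}
\mathbf E[Z;\mathcal C]=\mathbf E^<[Z]-\mathbf E^<[Z;\mathcal B]+\mathbf E[Z;\mathcal B\cap\mathcal C].
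\end{equation}
The first term is the central part. Conditioning on $(U_0,U_1)$ and using Lemma \ref{central}, we bound it by a constant times $|\bar f\bar g|+t^{-4}\lesssim\ell^{-2}$.

The other two terms form the extremal part. By shift invariance, summing over the long flights of a path amounts to taking flight $0$ long and integrating its starting time over $\R$. We thus compare each of these terms with
\[
J=\E\int_\R\mathbf 1_{\{T_0>\ell\}}\,\mathbf 1_{\{a\in[0,t]\text{ or }b\in[0,t]\}}\,Z\,da .
\]
Here flight $0$ occupies $[a,b]$, with $b-a=\ell$ or $b-a=T_0$ respectively, and all other flights are truncated. The term and $J$ agree on the paths for which only one long flight meets $[0,t]$. By Propositions \ref{tails} and \ref{markov}, their difference is at most a constant times
\[
t\sum_{j=1}^N\Pro(T_0>\ell,\,T_j>\ell)\lesssim t^2\ell^{-3-8\beta}+t^4\ve\lesssim t^{-1-\beta}.
\]

Given $(U_0,U_1)$, the past and the future of the chain are independent. The part of $J$ where $b\le t-s_0$ is therefore at most
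\[
\E\Big[\mathbf 1_{\{T_0>\ell\}}\int_{s_0}^t|h(U_1,s)|\,ds\Big]\lesssim t\ell^{-3}+t^{-4}\lesssim t^{-1-\beta}.
\]
The same bound holds where $a\ge s_0$. In the remaining part $T_0>t/2$, and $a\in[0,s_0]$ or $b\in[t-s_0,t]$. This contributes $O(s_0t^{-2})=O(t^{-1-\beta})$. The theorem follows from \eqref{model} and \eqref{split}. \qed

\subsection{Proof of Theorems \ref{th2} and \ref{th3}}

Modulo $\cL$, a corridor is the product of a $(d-1)$-dimensional torus and the interval $(0,w_H)$. Describe a trajectory that stays in $H$ by its initial point $(x,y)$, its final height $y'$, and the direction $v$ of its motion along the torus. Its normal velocity is $(y'-y)/t$. The integral of $f\cdot g\circ\Phi_t$ over these trajectories is thus $A_H/t$ times the mean of
\[
f(x,y,v)\,g(x+tv,y',v)
\]
over $x,y,y',v$, up to $o(1/t)$. In particular $F_H(t)\sim A_H/t$.

Expand in Fourier series in $x$. Since $d\ge3$, the variable $\langle k,v\rangle$ has a density for every mode $k\ne0$. By the Riemann--Lebesgue lemma and Parseval's identity, the mean tends to $\langle f_Hg_H\rangle_H$.

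Staying in two different corridors has probability $O(t^{-2})$. By \eqref{nsv}, the corridors then exhaust $\{\tau>t\}$ up to measure $o(1/t)$. So Theorem \ref{th2} follows from Theorem \ref{th1}.

On $\{\tau>t\}$ we have $\langle v(0),v(t)\rangle=1$. Theorem \ref{th1}, applied to the components of the velocity, gives the first statement of Theorem \ref{th3}. The second follows by integrating twice in time. \qed

\subsection{Convergence rate of the central part}\label{rate}

We prove Lemma \ref{central}. Reversing time only changes the sign of $\omega$ in $\cE_\omega$, so it is enough to treat $g$. Write $T=T_0^<$. Then $\E T\asymp1$, $\E T^2\le K$ and $\E T^4\lesssim\ell^2$.

We first extend the gap estimate to low frequencies. Put $w_\omega=\int_0^Te^{i\omega r}dr$. We claim that, for $|\omega|\le1/\ve$,
\begin{equation}\label{gap2}
\E|\phi|^2\lesssim K^7R,\qquad R:=\cE_\omega(\phi)+\big|\E[\phi(U_1)w_\omega]\big|^2+\ve\|\phi\|_\infty^2 .
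\end{equation}
For $|\omega|\ge K^{-3}$ this follows from \eqref{gap1}. Let $|\omega|<K^{-3}$. Since $\cE_0(|\phi|)\le\cE_\omega(\phi)$, inequality \eqref{gap0} gives $\Var|\phi|\le KR$. Hence
\[
\cE_0(\phi)\le2\cE_\omega(\phi)+2\E\big[|e^{i\omega T}-1|^2|\phi(U_1)|^2\big]\lesssim KR+|\omega|\,\E|\phi|^2 .
\]
By \eqref{gap0} again, $\Var\phi\lesssim K^2R+K^{-2}\E|\phi|^2$. Moreover $|\E w_\omega|\ge1/4$ and $\E|w_\omega|^2\le K$, so $|\E\phi|^2\lesssim R+K\Var\phi$. Altogether $\E|\phi|^2\lesssim K^3R+K^{-1}\E|\phi|^2$, which proves \eqref{gap2}.

Now subtract $\bar g$ from $h$. For $s\ge\ell$, the Markov property and the invariance of $\mathbf P^<$ give
\begin{equation}\label{renewal}
h(U_0,s)=\E[h(U_1,s-T)\,|\,U_0],\qquad \E\int_0^Th(U_1,s-r)\,dr=0 .
\end{equation}
Let $n=20/\beta$ and $W=s_0/(4n)$. For $0\le j\le n$ put
\[
I_j=[s_0-2jW,\ t+2jW],\qquad \mathcal N_j=\E\int_{I_j}h(U_0,s)^2ds .
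\]
Fix $j<n$. Let $\chi(s)=(1-\operatorname{dist}(s,I_j)/W)_+$ and $\psi=\chi h$. The functions $\psi(U_0,s)$ and $\psi(U_1,s-T)$ have the same $L^2$ norm. So the first identity in \eqref{renewal} yields
\begin{align*}
&\E\int|\psi(U_0,s)-\psi(U_1,s-T)|^2ds\\
&\qquad=2\,\E\int\psi(U_0,s)\big(\chi(s)-\chi(s-T)\big)h(U_1,s-T)\,ds\le\frac{2\ell}W\,\mathcal N_{j+1}.
\end{align*}
By the second identity we may replace $\chi(s-r)$ by $\chi(s-r)-\chi(s)$ in the next integral. Minkowski's inequality then gives
\[
\int\Big|\E\int_0^T\psi(U_1,s-r)\,dr\Big|^2ds\le\frac{\E T^4}{W^2}\,\mathcal N_{j+1}\lesssim\frac{\ell^2}{W^2}\,\mathcal N_{j+1}.
\]

Apply \eqref{gap2} to $\phi_\omega(u)=\int\psi(u,s)e^{i\omega s}ds$ and integrate over $|\omega|\le\Omega:=t^{10/\alpha}$. By Plancherel's theorem, the last two displays bound the first two terms of $R$. The third term contributes $O(K^7\ve t^2\Omega)=O(t^{-9})$.

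On $I_n$ the path $g(X_s)$ has $O(t)$ jumps and is H\"older between them. Hence
\[
\int|\psi(u,s+r)-\psi(u,s)|^2ds\lesssim tr^\alpha,\qquad 0<r\le1,
\]
and the frequencies $|\omega|>\Omega$ contribute $O(t\Omega^{-\alpha})=O(t^{-9})$. We obtain
\[
\mathcal N_j\lesssim K^7t^{-\beta}\mathcal N_{j+1}+t^{-9}\lesssim t^{-\beta/2}\mathcal N_{j+1}+t^{-9}.
\]
As $\mathcal N_n\lesssim t$, it follows that $\mathcal N_0\lesssim t^{-9}$. The Cauchy--Schwarz inequality completes the proof. \qed

\section{Details}\label{det}

In this section $c$, $C$ and the constants in $O(\cdot)$ depend only on $\cL$, and \emph{not} on $\rho$. We fix a number $\La$ that is large in terms of finitely many such constants. Then we take $\rho_0\le\La^{-5}$, with one more restriction in Section \ref{pgap}.

We write $P_v$ for the projection onto $v^\perp$, and
\[
p_j=L_j/\rho,\qquad \bar p_j=|\kappa_j|/(2\rho),\qquad\text{so that}\quad 1/(2\rho)\le\bar p_j\le p_j\le3\bar p_j .
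\]
The \emph{clearance} $\delta_j$ is the largest number in $[0,1]$ such that flight $j$ stays at distance at least $\rho(1+\delta_j)$ from all lattice points other than $z_j,z_{j+1}$. We begin with the geometry of one flight. Parts (i) and (ii) below are close to estimates in \cite{BGW} and \cite{MS}.

\begin{lemma}\label{lattice}
\begin{itemize}
\item[(i)] The directions of the free segments of length at least $x\ge1/2$ lie in a set $\mathcal D_x$ such that $|\mathcal D_x\cap B|\lesssim\sigma^{d-2}/x$ for every ball $B$ of radius $\sigma$.
\item[(ii)] $L_j\le C\rho^{1-d}\theta_j^{-d}$.
\item[(iii)] Let $L\ge1$ and $s\ge\rho$. The number of symbols of flights with $L\le|\kappa|<2L$ that lie within distance $s$ of a given line through the origin is at most
\[
C\min(1,\rho+\rho^{d-1}L)\,(L/\rho)\,(s/\rho)^{d-2}.
\]
\item[(iv)] $\mu(\theta_0<\eta)+\mu(\delta_0<\eta)\le C\eta$.
\end{itemize}
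\end{lemma}

\begin{proof}
(i) We use Khinchin's flatness theorem (see \cite{KL}): on a convex body with no interior lattice point, some nonzero $\zeta\in\cL^*$ has oscillation at most $C$. Apply it to the cylinder of radius $\rho$ around the segment. We get a primitive $\zeta$ with
\begin{equation}\label{flat}
|\zeta|\le C/\rho,\qquad|\langle\zeta,v\rangle|\le C/x .
\end{equation}
Each such band of directions meets $B$ in measure at most $C\sigma^{d-2}/(x|\zeta|)$, and $\sum_\zeta|\zeta|^{-1}\le C\rho^{1-d}$.

(ii) Take $z_j=0$. The lens $\{y\perp v_j:|y\pm\rho P_{v_j}n_j|<\rho\}$ is convex and symmetric, with volume at least $c\rho^{d-1}\theta_j^d$. If the bound fails, Minkowski's theorem gives a nonzero lattice point $y+sv_j$ with $y$ in the lens and $0\le s<L_j$. Then $s\ge1/2$, so this point is at distance less than $\rho$ from the flight. This is impossible.

(iii) We may assume $s\le2L$. The number of all lattice points in the region is at most
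\begin{equation}\label{tube}
CL(1+s)^{d-1}\le C(\rho+\rho^{d-1}s)(L/\rho)(s/\rho)^{d-2}.
\end{equation}
It remains to obtain the factor $1$ when $s\ge1/\rho$. By \eqref{flat}, every symbol satisfies $|\langle\zeta,\kappa\rangle|\le C$ for a primitive $\zeta$ with $|\zeta|\le C/\rho$. For each $\zeta$ this leaves boundedly many translates of $\cL\cap\zeta^\perp$. That lattice has covolume $c|\zeta|$. Its covering radius is at most $C|\zeta|\le Cs$, because in a basis $(e_i)$ of $\cL$ it contains the vectors $\zeta_ie_k-\zeta_ke_i$. So $\zeta$ accounts for at most $CLs^{d-2}/|\zeta|$ symbols. Now sum over $\zeta$.

(iv) The bound for $\theta_0$ is immediate. The measure $\mu$ is the invariant measure on oriented lines, normalized by the lines that hit one ball. Up to a lattice translation, a flight with $\delta_0<\eta$ is determined by a line whose distance from the origin lies in $[\rho,\rho(1+\eta))$. These lines have measure $(1+\eta)^{d-1}-1$.
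\end{proof}

\subsection{Comparison of orbits}

Given a word $\kappa_0,\dots,\kappa_{k-1}$ and normals $n_0,n_k$, minimize the convex function $\sum_j|\kappa_j+\rho(n_{j+1}-n_j)|$ over $|n_j|\le1$, $0<j<k$. The minimizers are the solutions of \eqref{law} with multipliers $\theta_j\ge0$ that vanish when $|n_j|<1$. We call them \emph{relaxed orbits}. They always exist, but they may cross scatterers. Every orbit is a relaxed orbit.

We compare an orbit with a relaxed orbit. Differences are denoted by $\Delta$, and $\theta_j$ refers to the orbit. Put $Q_j^-=\langle\Delta n_j,\Delta v_{j-1}\rangle$ and $Q_j^+=\langle\Delta n_j,\Delta v_j\rangle$.

\begin{lemma}\label{comp}
At every collision, and along every flight with a common symbol,
\begin{equation}\label{Q}
Q_j^+-Q_j^-\ge\theta_j|\Delta n_j|^2,\qquad Q_{j+1}^--Q_j^+\ge\bar p_j|\Delta v_j|^2 .
\end{equation}
Suppose that $Q_i^+\ge0$, for instance $\Delta n_i=0$, and that the symbols of flights $i,\dots,j-1$ agree, where $j>i$. Then
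\begin{equation}\label{contr}
|\Delta v_{j-1}|\le2\rho|\Delta n_j|,\qquad\theta_j|\Delta n_j|\le|\Delta v_j| .
\end{equation}
The same holds with time reversed.
\end{lemma}

\begin{proof}
Let primes refer to the relaxed orbit. The first difference equals
\[
2\theta_j\langle n_j-n_j',n_j\rangle+2\theta_j'\langle n_j'-n_j,n_j'\rangle .
\]
Its first term is at least $\theta_j|\Delta n_j|^2$ and its second term is nonnegative. The second difference equals $(L_j+L_j')|\Delta v_j|^2/(2\rho)$. If $Q_i^+\ge0$, then $Q_j^-\ge\bar p_{j-1}|\Delta v_{j-1}|^2$ and $Q_j^+\ge\theta_j|\Delta n_j|^2$. The Cauchy--Schwarz inequality gives \eqref{contr}.
\end{proof}

We recall the evolution of a wave front, with lengths in units of $\rho$ (see \cite{BCST}). Let $B\ge0$ be its curvature operator on $v^\perp$. A flight of length $p$ multiplies the cross-section by $\det(I+pB)$ and replaces $B$ by $B(I+pB)^{-1}$. A collision preserves the cross-section $\theta\,dn$. After the two planes are identified by the reflection, it gives $B^+=B^-+\Theta$, where
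\[
\langle\Theta x,x\rangle=2\theta|x|^2+2\langle x,n\rangle^2/\theta .
\]
The eigenvalues of $\Theta$ are $2/\theta$, once, and $2\theta$, with multiplicity $d-2$.

By Lemma \ref{comp}, an orbit $x$ on the collisions $[0,k]$ is determined by its word and by $n_0,n_k$. Following the front issued from the initial point, we find that $\mu=\varphi(x)\,dn_0\,dn_k$ on each word, where
\[
\varphi=c\,\theta_0\theta_k\,p_0^{1-d}\prod_{0<j<k}\det(I+p_jB_j^+)^{-1},\qquad B_1^-=I/p_0 .
\]
Consider the Hessian of the length,
\[
\sum_jp_j^{-1}|P_{v_j}(y_{j+1}-y_j)|^2+\sum_j2\theta_j|y_j|^2,\qquad y_j\perp n_j,\quad y_0=y_k=0 .
\]
The change of variables $y_j\mapsto P_{v_j}y_j$ has Jacobian $\theta_j$. In the new variables, the pivots of block Gaussian elimination are $B_j^++I/p_j$. Therefore
\begin{equation}\label{hill}
\varphi=\frac{c\,\theta_0\theta_k}{\det(I+M)}\prod_{0\le j<k}p_j^{1-d}\prod_{0<j<k}2^{1-d}\theta_j^{3-d}.
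\end{equation}
Here $M=\sum_jM^{(j)}\ge0$ is the block tridiagonal form on $(\R^d)^{k-1}$ given by
\[
M^{(j)}(y)=p_j^{-1}|P_{v_j}(\Pi_{j+1}y_{j+1}-\Pi_jy_j)|^2,\qquad\Pi_j=(2\theta_j)^{-1/2}P_{n_j}.
\]
The form $M^{(j)}$ depends only on flight $j$. The Schur complement of $I+M$ at a site $i$ lies between $I$ and $I+M_{ii}$. Hence
\begin{equation}\label{glue}
\varphi(x)\asymp\varphi(x|_{[0,i]})\,\varphi(x|_{[i,k]})\qquad\text{if }\theta_i\ge1/(4\La).
\end{equation}

Define the \emph{margin} of a flight by $\gamma_j=(\theta_j\theta_{j+1})^2\delta_j$.

\begin{lemma}\label{stab}
Consider a relaxed orbit with unit end normals. Suppose that each of its flights $j$ has the symbol of some true flight of margin $\gamma_j$, and normals within $\eta_j\gamma_j$ of those of that flight, where $\eta_j\le c$. Then it is an orbit. The logarithms of $\theta_j,\theta_{j+1},\delta_j,p_j$ differ by at most $C\eta_j$ for the two flights. Exchanging their forms $M^{(j)}$ changes $\ln\det(I+M)$ by at most $C\eta_j$.
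\end{lemma}

\begin{proof}
The quantities $v_j$, $p_j$, $\delta_j$, $\langle n_j,v_j\rangle$ and $\langle n_{j+1},v_j\rangle$ move by at most $C\eta_j\gamma_j$. So each flight avoids the other balls, and $\langle n_j,v_j\rangle>0>\langle n_{j+1},v_j\rangle$. The velocity then turns at each collision, which forces $|n_j|=1$. The form $M^{(j)}$ moves by at most $C\eta_j$ and involves two sites only. The last claim follows because $\|(I+M)^{-1}\|\le1$ along the linear interpolation.
\end{proof}

For an orbit starting at collision $0$ we define
\begin{equation}\label{radius}
r_0=1,\qquad r_{j+1}=(\theta_j\theta_{j+1})^3\min(\La r_j,\delta_j).
\end{equation}
These numbers measure how far the end point can be moved.

\begin{lemma}\label{ball}
There is $c_0=c_0(\cL)>0$ with the following property. Let $x$ be an orbit on $[0,k]$. Every relaxed orbit with the same word, the same $n_0$, and a unit end normal within $c_0r_k$ of $n_k$ is an orbit. Its density $\varphi$ differs from that of $x$ by a factor at most $2$. For $j<k$, each of $\theta_j,\theta_{j+1},\delta_j,r_{j+1}$ differs by a factor at most $\exp(2^{j-k})$.
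\end{lemma}

\begin{proof}
By \eqref{contr}, $|\Delta n_j|\le(2\rho/\theta_j)|\Delta n_{j+1}|$. Since $r_{j+1}\le\theta_j\La r_j$ and $4\rho\La\le1$, backward induction gives $|\Delta n_j|\le c_0r_j2^{j-k}$. Since also $r_{j+1}\le\theta_j\gamma_j$, Lemma \ref{stab} applies with $\eta_j=2c_02^{j-k}$. Sum the errors in \eqref{hill} and \eqref{radius}, and take $c_0$ small.
\end{proof}

\subsection{Grazing collisions}

\begin{lemma}\label{count}
Consider a front arriving at collision $1$, which is either a plane wave or is issued from a fixed point along a fixed word. Let $\Gamma$ be a set of its rays on which $|v_0-e|\le\theta_1$, for a fixed unit vector $e$. Let $\mathcal D\subset S^{d-1}$ meet every ball of radius $\sigma$ in measure at most $\eta\sigma^{d-2}$. Then
\[
\int_\Gamma\mathbf 1_{\mathcal D}(v_k)\prod_{j=1}^k\theta_j^{-1/2}\;\theta_1\,dn_1\le C^k\eta .
\]
\end{lemma}

\begin{proof}
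Fix a word $\kappa_1,\dots,\kappa_{k-1}$ and dyadic numbers $\vartheta_j\le1$. Consider the class of rays with this word and with $\vartheta_j/2<\theta_j\le\vartheta_j$ for $1\le j\le k$. Put
\[
\sigma_1=\vartheta_1,\qquad\sigma_{j+1}=\min(\sigma_j,1/\bar p_j)+\vartheta_{j+1}.
\]
The velocity $v_j$ is within $2/\bar p_j$ of $\kappa_j/|\kappa_j|$, and $|v_{j+1}-v_j|\le2\vartheta_{j+1}$. By induction, $v_j$ is within $4\sigma_j$ of a unit vector determined by $\vartheta_1,\kappa_1,\dots,\kappa_{j-1},\vartheta_j$.

Next we bound the Jacobian of $v_k$ with respect to $\theta_1dn_1$. Define
\[
a_1=1,\quad b_0=0,\quad b_j=b_{j-1}+2\theta_ja_j,\quad a_{j+1}=a_j+p_jb_j .
\]
The evolution of the curvature is monotone, so $B_j^-\ge(b_{j-1}/a_j)I$. From the eigenvalues of $\Theta$ we get
\[
\det(I+p_jB_j^+)\ge\frac{p_j}{\theta_j}\Big(\frac{a_{j+1}}{a_j}\Big)^{d-2},\qquad\det B_k^+\ge\frac1{\theta_k}\Big(\frac{b_k}{a_k}\Big)^{d-2}.
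\]
The Jacobian is thus at least $b_k^{d-2}\theta_k^{-1}\prod_{j<k}(p_j/\theta_j)$. With the same initial values, the recursion
\[
\tilde b_j=\tilde b_{j-1}+\vartheta_j\tilde a_j,\qquad\tilde a_{j+1}=\max(\tilde a_j,\bar p_j\tilde b_j)
\]
has a smaller solution, and $\tilde b_j/\tilde a_j=\sigma_j$. Hence $b_k\ge\sigma_k\prod_{j<k}\max(1,\bar p_j\sigma_j)$.

Any two rays of the front have $Q_1^-\ge0$, so by \eqref{Q} the map $n_1\mapsto v_k$ is injective on the class. The rays of the class with $v_k\in\mathcal D$ therefore have measure at most
\[
C\eta\,\vartheta_k\prod_{j<k}\frac{\vartheta_j}{\bar p_j\max(1,\bar p_j\sigma_j)^{d-2}} .
\]
Given the earlier data, $\kappa_j$ lies within $C\rho\max(1,\bar p_j\sigma_j)$ of a fixed line. Apply Lemma \ref{lattice}(iii) on each dyadic range of $|\kappa_j|$ allowed by Lemma \ref{lattice}(ii). The sum of the $j$-th factor over $\kappa_j$ is then at most $C\vartheta_j\ln(2/\vartheta_j)$. Now insert the weights $\theta_j^{-1/2}$ and sum over $\vartheta_k,\kappa_{k-1},\vartheta_{k-1},\dots$, in this order. Each step costs a constant, because $\sum_\vartheta\vartheta^{1/2}\ln(2/\vartheta)<\infty$.
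\end{proof}

The measure $\mu$ is proportional to $dv_0\,\theta_1dn_1$, so it is an average of plane waves. Taking $\mathcal D=S^{d-1}$ we obtain
\begin{equation}\label{LD}
\E_\mu\prod_{j=1}^k\theta_j^{-1/2}\le C^k .
\end{equation}

\subsection{Growth}

We now show that the radii \eqref{radius} are seldom small.

\begin{lemma}\label{miss}
Let $x$ be an orbit on $[0,k]$, $k\ge1$, and let $r=c_0r_k$. Continue the orbits of Lemma \ref{ball} by one flight. For $\eta\le1$, the fraction of the cap of radius $r$ about $n_k$ on which $\delta_k<\eta$ is at most
\[
C\theta_k^{-2d}\big(\sqrt\rho\,\eta/r+\sqrt\eta\big).
\]
\end{lemma}

\begin{proof}
Write $\theta=\theta_k$. On the cap the outgoing velocities differ by at most $Cr$. If $\delta_k<\eta$, the ray enters the sphere of radius $\rho(1+\eta)$ about some lattice point $z$, at a point whose normal $n$ satisfies $|\langle n,v_k\rangle|\le\sqrt{2\eta}$. Fix $z$ and put
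\[
p=|z-z_k|/\rho,\qquad a=\min(1,pr),\qquad b=\max(1,pr).
\]
By Lemma \ref{lattice}(ii), $\rho^dp\le C\theta^{-d}$.

Near $z$ the rays concerned stay within $C\rho a$ of any one of them, and their directions differ by at most $Cr$. So the normals $n$ fill a set of area at most $Ca^{d-2}(\sqrt\eta+r)$. Two of these rays cannot meet: they have $Q_k^+>0$, and the form in \eqref{Q} increases along a flight. The cross-section has grown by a factor at least $(p\theta)^{d-1}$. These rays thus occupy a fraction of the cap which is at most
\[
C\theta^{-d}\sqrt\eta\,(\sqrt\eta+r)\,a^{d-2}(pr)^{1-d}.
\]

The point $z$ lies within $C\rho b$ of the central ray. As in \eqref{tube}, a dyadic range of $p$ contains at most $C(\rho p+\rho^dpb^{d-1})$ such points. Since $ab=pr$, this range contributes at most
\[
C\theta^{-d}\sqrt\eta\,(\sqrt\eta+r)(\rho/r+\rho^dp)\le C\theta^{-d}\big(\rho\eta/r+(\rho+\rho^dp)\sqrt\eta\big).
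\]
There are at most $C\rho^{-1/2}\theta^{-1}$ ranges, and the values of $\rho^dp$ add up to at most $C\theta^{-d}$.
\end{proof}

\begin{lemma}\label{growth}
For $k\ge m\ge1$ and $\eta>0$,
\[
\mu\big(r_j<1/\La\text{ for all }k-m<j\le k\big)\le\La^{-cm},\qquad\mu(r_k<\eta)\lesssim\eta^c .
\]
\end{lemma}

\begin{proof}
Put $\lambda_j=\max\big(1,\min(\La r_j,1)/\delta_j\big)$, so that
\[
r_{j+1}=(\theta_j\theta_{j+1})^3\min(\La r_j,1)/\lambda_j .
\]
We first show that $G_k=\prod_{j=i}^{k-1}\theta_j^{2d}\lambda_j^{1/4}$ satisfies
\begin{equation}\label{loss}
\E_\mu G_k\le C^{k-i}.
\end{equation}
The factor $j=0$ is handled by Lemma \ref{lattice}(iv). Let $k\ge1$. Fix $n_0$ and the word up to collision $k$, and regard everything as a function of $n=n_k$. Let $B(n)$ be the cap of radius $c_0r_k(n)$ about $n$.

By Lemma \ref{miss} and $\sqrt\rho\,\La\le1$, the set $\{\lambda_k>y\}$ fills a fraction at most $C\theta_k^{-2d}y^{-1/2}$ of $B(n)$. So the mean of $\xi=\theta_k^{2d}\lambda_k^{1/4}$ over $B(n)$ is at most $C$. By Lemma \ref{ball}, $G_k\varphi$ varies on $B(n)$ by a bounded factor, and $r_k$ by a factor at most $2$. In particular $n'\in B(n)$ whenever $|n-n'|\le c_0r_k(n')/2$. Fubini's theorem gives
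\[
\int G_k\varphi\,\xi\,dn\le C\int G_k\varphi\,\Big(\frac1{|B(n)|}\int_{B(n)}\xi\Big)dn\le C\int G_k\varphi\,dn ,
\]
and \eqref{loss} follows by induction.

Let $Z_{i,k}=\prod_{j=i}^{k-1}\lambda_j(\theta_j\theta_{j+1})^{-3}$, which is at most $G_k^4\prod_{j=i}^k\theta_j^{-8d-6}$. By \eqref{LD}, \eqref{loss} and the Cauchy--Schwarz inequality, $\E_\mu Z_{i,k}^{c}\le C^{k-i}$ with $c=1/(32d+24)$.

Suppose that $r_k<\eta\le1/\La$, and let $i<k$ be the last index with $r_i\ge1/\La$. The recursion gives $Z_{i,k}=\La^{k-i-1}/r_k$. By Markov's inequality, this event has probability at most $(\La\eta)^c(C\La^{-c})^{k-i}$. Summing over $i$ gives the second bound. Taking $\eta=1/\La$ and summing over $i\le k-m$ gives the first, with $c/2$ in place of $c$.
\end{proof}

\subsection{Proof of Proposition \ref{tails}}

Lemma \ref{lattice}(i) gives $F(x)\lesssim1/x$. Since $F(x)=\E_\mu(L_0-x)_+/\E_\mu L_0$, the first bound follows.

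Let $m$ be the least integer with $\La^{-cm}\le x^{-4}$, where $c$ is from Lemma \ref{growth}. As $\La$ is large, $C^m\lesssim x^{2\beta}$. If $L_j>x$, then Lemma \ref{lattice} gives
\[
v_j\in\mathcal D_x,\qquad\theta_j^{1/2}\lesssim x^{-1/(2d)}=x^{-10\beta}.
\]
For $j\le m$ we apply Lemma \ref{count} to the plane waves with $v_0\in\mathcal D_x$. The terms with $j\le m$ then add up to at most a constant times $C^mx^{-2-10\beta}$.

Let $j>m$. Outside a set of measure $x^{-4}$, there is $k\in(j-m,j]$ with $r_k\ge1/\La$. Fix $k$, $n_0$ and the word up to collision $k$. On the set $\Gamma=\{r_k\ge1/\La\}$ we have $\theta_k\ge1/\La$, and $\varphi\lesssim\int\varphi\,dn_k$ by Lemma \ref{ball}. The incoming velocity is within $4\rho\le\theta_k$ of the direction of $\kappa_{k-1}$. By Lemma \ref{count}, the conditional probability of $\Gamma\cap\{L_j>x\}$ is at most a constant times $C^mx^{-1-10\beta}$. We sum over $k$ and over the words with $|\kappa_0|>x-1$, and obtain
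\[
\mu(L_0>x,L_j>x)\lesssim C^mx^{-3-10\beta}+x^{-4}\lesssim x^{-3-8\beta}.
\]
This proves the proposition. \qed

\subsection{Proof of Proposition \ref{markov}}

Call an orbit on $[0,N]$ \emph{good} if all its margins are at least $\La^{-m/8}$, and $\prod_{j\in I}\theta_j\ge\La^{-|I|}$ for every interval $I$ of at least $m/2$ collisions. On such intervals
\begin{equation}\label{good}
\prod_{j\in I}(2\rho/\theta_j)\le\La^{-|I|}.
\end{equation}
By \eqref{LD} and Lemma \ref{lattice}(iv), the set $\mathcal G$ of good orbits satisfies $\mu(\mathcal G^c)\le CN\La^{-cm}$.

Compare an orbit that is good on $[-m,m+1]$ with the orbit that defines its model flight. If $Q_1^+\ge0$, then \eqref{contr} and \eqref{good} give $Q_1^+\le2|\Delta v_1|\le\La^{-m/2}$. So this upper bound holds in all cases, and likewise $Q_0^-\ge-\La^{-m/2}$. By \eqref{Q},
\[
\theta_0|\Delta n_0|^2+\theta_1|\Delta n_1|^2\le2\La^{-m/2}.
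\]
This proves the second statement, with $\La^{-cm}$ in place of $\ve$.

For the first statement, write an orbit on $[0,N]$ as $(a,u,b)$. Here $u$ is the word of flights $s,\dots,s+2m-1$, while $a$ consists of $n_0$ and the earlier symbols, and $b$ of the later symbols and $n_N$. We set $\varphi=0$ on data that are not realized by an orbit. Let $x=(a,u,b)$ and $x'=(a',u,b')$ be good, and let $y$, $y'$ be relaxed orbits with data $(a,u,b')$, $(a',u,b)$. We claim that $y,y'$ are orbits and that
\begin{equation}\label{swap}
\varphi(y)\varphi(y')\ge(1-CN\La^{-cm})\,\varphi(x)\varphi(x').
\end{equation}

Put $s_1=s+m/2$ and $s_2=s+3m/2$. By \eqref{contr} and \eqref{good}, the normals of $y$ are within $2\La^{-m/2}$ of those of $x$ for $j\le s_2$, and of those of $x'$ for $j\ge s_1$. The symmetric statement holds for $y'$. By Lemma \ref{stab}, both are orbits. Moreover, all factors of \eqref{hill} other than the determinant cancel in \eqref{swap}, up to the stated error.

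At the same cost, we may assume that the four matrices agree on flights $s_1,\dots,s_2-1$ with that of $x$, and on each side with that of $x$ or $x'$. Let $\Delta_-$ and $\Delta_+$ be the differences on the left and on the right. They are supported on the sites $j\le s_1$ and $j\ge s_2$, and have norm at most $C\La^{m/8}$. Interpolate linearly on each side. The mixed second derivative of $\ln\det(I+M)$ is
\[
-\operatorname{tr}(R\Delta_-R\Delta_+),\qquad R=(I+M)^{-1}.
\]
Let $R_j$ be the block of $R$ with rows at most $j$ and columns at least $s_2$. Every principal submatrix of $I+M$ has an inverse of norm at most one, and $M$ is tridiagonal. Hence, for $j<s_2$,
\[
\|R_j\|\le\|M_{j,j+1}\|\,\|R_{j+1}\|\le\rho(\theta_j\theta_{j+1})^{-1/2}\|R_{j+1}\| .
\]
It follows that $\|R_{s_1}\|\le\La^{-m}$, and the trace is at most $CN\La^{-m}$. This proves \eqref{swap}.

Integrate \eqref{swap} over the good $x'$ with word $u$. Denoting marginal densities again by $\varphi$, we find that on $\mathcal G$
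\[
\frac{\varphi(a,u)\,\varphi(u,b)}{\mu(u)}\ge(1-CN\La^{-cm})\,\mu(\mathcal G\,|\,u)\,\varphi(a,u,b).
\]
So $a$ and $b$ are conditionally independent given $u$, up to $CN\La^{-cm}$ in total variation. Apply this to each new symbol in turn and add the errors. This gives the first statement, if $c_*$ is small and $m$ is large. \qed

\subsection{Proof of Proposition \ref{gap}}\label{pgap}

Fix a finite symmetric set $\mathcal V$ of primitive lattice vectors whose directions are $\La^{-3}$-dense in the sphere. Take $\rho_0$ so small that each segment $[0,z]$, $z\in\mathcal V$, stays at distance at least $3\rho_0$ from the other lattice points. Then no flight with symbol in $\mathcal V$ can be obstructed. For an orbit ending at collision $N$, define $r_j^*$ by \eqref{radius} with time reversed and $r_N^*=1$.

\medskip\noindent\emph{Step 1: connecting two orbits.}
Let $x$ be an orbit on $[0,i]$ with $r_i\ge1/\La$, and let $x'$ be an orbit on $[i+3,N]$ with $r_{i+3}^*\ge1/\La$. We choose three symbols in $\mathcal V$, with directions prescribed up to $\La^{-3}$. The symbol $\kappa_i$ points along the velocity with which $x$ leaves collision $i$. The symbol $\kappa_{i+2}$ points along the velocity with which $x'$ enters collision $i+3$. The symbol $\kappa_{i+1}$ is orthogonal to both.

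Let $y$ be a relaxed orbit with the concatenated word and the end normals $n_0(x)$, $n_N(x')$. Its velocity turns by almost a right angle at $i+1$ and $i+2$. Compare it with $x$. Since $\theta_i\ge r_i$, inequality \eqref{contr} gives
\[
|\Delta v_{i-1}|\le|\Delta n_i|\le\La|\Delta v_i|\le2\La^{-2}\le c_0r_i .
\]
So the velocity turns at $i$ as well, the normal there is a unit vector, and Lemma \ref{ball} applies. The same holds at $i+3$. Thus $y$ is an orbit, and $\varphi(y)\asymp\varphi(x)\varphi(x')$ by \eqref{glue}.

All this remains true for the \emph{companion} $\tilde y$, the relaxed orbit with the same end normals in which $\kappa_{i+1}$ is replaced by $-\kappa_{i+1}$. Let $Y$ be the set of orbits whose companion is an orbit with $\varphi(\tilde y)\asymp\varphi(y)$, with the constants just obtained. Let $\mathcal A$, $\mathcal A'$ be events determined by the symbols before collision $i$ and after collision $i+3$, respectively. Integrating over $x$ and $x'$ gives
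\begin{equation}\label{conn}
\mu(\mathcal A\cap\mathcal A'\cap Y)\gtrsim\mu(\mathcal A,\ r_i\ge1/\La)\;\mu(\mathcal A',\ r_{i+3}^*\ge1/\La).
\end{equation}

\medskip\noindent\emph{Step 2: proof of \eqref{gap0}.}
Let $\mathcal A$ and $\mathcal A'$ prescribe the first and the last $2m$ symbols to be $u$ and $u'$. Sum \eqref{conn} over all $i,N$ such that $i$ and $N-i-3$ lie in $(2m,3m]$. By Lemma \ref{growth}, the resulting right side is at least $a(u)a'(u')$, where $a,a'$ are measures below the law of $U_0$, each of mass at least $1-\La^{-cm}$. The triangle inequality gives $\E_\mu|\phi(U_0)-\phi(U_j)|^2\le j^2\cE_0(\phi)$. Therefore
\[
\sum_{u,u'}a(u)a'(u')|\phi(u)-\phi(u')|^2\lesssim m^4\cE_0(\phi),
\]
and so
\begin{equation}\label{var}
\Var\phi\lesssim m^4\cE_0(\phi)+\La^{-cm}\|\phi\|_\infty^2 .
\end{equation}

\medskip\noindent\emph{Step 3: choice of a scale.}
From now on $i=2m$ and $N=6m$. By \eqref{conn} and Lemma \ref{growth}, $\mu(Y)\gtrsim1$. An orbit and its companion share the words $U_m$ and $U_{5m}$. Our aim is to show that their clocks $\mathcal T=\sum_{j=m}^{5m-1}T_j^<$ often have different phases.

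Put $m_1=\lceil\sqrt m\rceil$. Call an orbit on $[0,N]$ \emph{regular} if it is good, if all $L_j\le\ell-1$, if all $r_j,r_j^*\ge\La^{-m_1}$, and if $\prod_{j\in I}\theta_j\ge\La^{-m_1}$ on every interval $I$ of $m_1$ collisions. By \eqref{LD}, Lemma \ref{growth} and Proposition \ref{tails}, the other orbits have measure $o(1/m)$.

Let $y\in Y$ and $\tilde y$ be regular, and put $\sigma_k=|\Delta v_{k-1}|$. Then $\sigma_{2m+2}\ge1$. For $2m+2\le k<N$, inequality \eqref{contr} with time reversed gives
\begin{equation}\label{rev}
\theta_k|\Delta n_k|\le\sigma_k,\qquad\sigma_{k+1}\le2\rho|\Delta n_k| .
\end{equation}
Hence $\sigma_k\le2\La^{-m}$ for $k\ge3m+2$. In the other direction, \eqref{law} and $\theta_k^2=1-|P_{v_k}n_k|^2$ give
\begin{gather*}
\sigma_k\le\sigma_{k+1}+4|\Delta n_k|,\qquad\theta_k|\Delta n_k|\le C\big(|P_{v_k}\Delta n_k|+\sigma_{k+1}\big),\\
|P_{v_k}\Delta n_k|\le3\bar p_k\sigma_{k+1}+|\Delta n_{k+1}| .
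\end{gather*}
With \eqref{rev} and Lemma \ref{lattice}(ii), this yields $\sigma_{k+1}\gtrsim(\theta_k\theta_{k+1})^{d+1}\sigma_k$.

Let $\sigma_*=\La^{-2m_1}\min(1,|\omega|^{-1/2})$, which exceeds $2\La^{-m}$ if $c_*$ is small. Consider the last index at which $\sigma_k>\sigma_*$. Among the next $m_1$ indices there is one with $\theta_k\ge1/\La$. We have thus found $k\in(2m+2,4m]$ such that
\begin{equation}\label{scale}
\theta_k\ge1/\La,\qquad e^{-C_\rho m_1}\sigma_*\le\sigma_k\le\sigma_* ,
\end{equation}
where $C_\rho$ may depend on $\rho$. Fix $k$ so that the set $Y_k$ of such orbits $y$ has measure $\gtrsim1/m$.

\medskip\noindent\emph{Step 4: the difference of the clocks.}
Fix $y\in Y_k$ and write $\sigma=\sigma_k$. Let $B$ be the cap of radius $\La^3\sigma$ about $n_k$. For large $m$, Lemma \ref{ball} applies on the dilated cap $5B$ to both $y|_{[0,k]}$ and $\tilde y|_{[0,k]}$. For $n\in5B$, let $D(n)$ be the difference of the lengths of the two resulting orbits that end at $n$.

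The differential of $D$ is $\rho$ times the difference of the two final velocities. By \eqref{contr}, this difference is $\Delta v_{k-1}+O(\rho\La^3\sigma)$. Since $\rho\le\La^{-5}$, on $B$ we have
\[
D(n)=D(n_k)+\rho\langle G,n-n_k\rangle+O(\rho\La\sigma^2),\qquad G=P_{n_k}\Delta v_{k-1}.
\]
As $\theta_k\ge1/\La$, we have $c\sigma/\La\le|G|\le\sigma$.

Let $y'$ be the orbit on $[0,N]$ that has the initial normal and the first $k$ symbols of $y$, and has normal $n\in B$ at collision $k$. Suppose that $y'$ is regular, and let $\tilde n$ be the normal of its companion $\tilde y'$ at collision $k$. Comparing $y'$ with $y$ and $\tilde y'$ with $\tilde y$ by \eqref{contr}, we see that the incoming velocities of $y'$ and $\tilde y'$ differ by at most $2\sigma+2\rho|\tilde n-n|$. Then \eqref{rev} gives $|\tilde n-n|\le C\La\sigma$.

In particular the velocity of $\tilde y'$ turns at $k$, so $\tilde n$ is a unit vector, and $\tilde n\in5B$. Apply Lemma \ref{ball} on $[0,k]$ and, with time reversed, on $[k,N]$. It shows that $\tilde y'$ is an orbit. Together with \eqref{glue}, it also gives
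\[
\frac{\varphi(\tilde y')}{\varphi(y')}\asymp\frac{\varphi(\tilde y|_{[0,k]})}{\varphi(y|_{[0,k]})}\asymp\frac{\varphi(\tilde y)}{\varphi(y)}\asymp1 .
\]

Both $y'$ and $\tilde y'$ minimize length. Using the part of each on $[k,N]$ to build a competitor for the other, we find that the difference of their lengths lies between $D(n)$ and $D(\tilde n)$. It therefore equals $D(n)+O(\rho\La\sigma^2)$.

Suppose that $\tilde y'$ is regular too. By \eqref{contr} and \eqref{good}, the first $m$ flights of the two orbits have the same lengths up to $C\La^{-m}$, and so do the last $m$. For the other flights, $|T_j^<-L_j|\le\La^{-cm}$ by the proof of Proposition \ref{markov}. If $c_*$ is small and $m$ is large, \eqref{scale} shows that these errors add up to less than $\rho\sigma^2$. Hence
\[
\mathcal T(y')-\mathcal T(\tilde y')=D(n_k)+\rho\langle G,n-n_k\rangle+O(\rho\La\sigma^2).
\]
On $B$ the linear term has amplitude between $c\rho\La^2\sigma^2$ and $\rho\La^3\sigma^2$. It dominates the error because $\La$ is large. Also $|\omega|\La^3\sigma^2\le1$. So there is a set filling half of $B$ on which, whenever $y'$ and $\tilde y'$ are regular,
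\begin{equation}\label{phase}
\big|e^{i\omega\mathcal T(y')}-e^{i\omega\mathcal T(\tilde y')}\big|\ge c|\omega|\rho\La^2\sigma^2\ge e^{-C_\rho m_1}\min(1,|\omega|),
\end{equation}
with a new constant $C_\rho$.

\medskip\noindent\emph{Step 5: proof of \eqref{gap1}.}
Fix $n_0$ and the first $k$ symbols. Among the caps $B$ centred at points of $Y_k$, choose disjoint ones whose dilates $5B$ cover these points. The density is constant up to a factor $4$ on each $5B$. So the half caps of Step 4 have total measure at least $c\mu(Y_k)\gtrsim1/m$. We discard the orbits that are not regular or whose companion is not regular. Since the densities are comparable, these have measure $o(1/m)$. There remains a set $Y'$ with $\mu(Y')\gtrsim1/m$, on which \eqref{phase} holds and $\varphi(\tilde y')\asymp\varphi(y')$.

Let $\Xi=|\phi(U_m)-e^{i\omega\mathcal T}\phi(U_{5m})|$. By the triangle inequality, $\E_\mu\Xi^2\le(4m)^2\cE_\omega(\phi)$. On $Y'$, inequality \eqref{phase} gives
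\[
\min(1,|\omega|)\,|\phi(U_m)|\le e^{C_\rho m_1}\big(\Xi(y')+\Xi(\tilde y')\big).
\]
The passage to the companion is injective and preserves $dn_0\,dn_N$. Squaring and integrating, we get
\[
\min(1,\omega^2)\,\E_\mu\big[|\phi(U_m)|^2;Y'\big]\lesssim m^2e^{2C_\rho m_1}\cE_\omega(\phi).
\]
Finally,
\[
\E|\phi|^2\lesssim m\,\E_\mu\big[|\phi(U_m)|^2;Y'\big]+m\Var|\phi| ,
\]
and $\Var|\phi|$ is bounded by \eqref{var}, since $\cE_0(|\phi|)\le\cE_\omega(\phi)$. This proves \eqref{gap1}, for $C_*$ large and $c_*$ small. \qed

\end{document}
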